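\documentclass[12pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Long MDS codes]{On the lengths of MDS codes that are not Reed--Solomon codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

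\begin{abstract}
Fix $\eps>0$ and let $q$ be a sufficiently large prime power. We prove that every $[n,k]_q$ MDS code with $q^\eps\le k\le n-q^\eps$ and $n>\frac{q+1}{2}+\sqrt q$ is a generalized Reed--Solomon code. The bound on $n$ is best possible when $q$ is an odd square. More generally, in this range of dimensions every MDS code of length at least $q^{1-\delta}$, where $\delta=\delta(\eps)>0$, comes from a curve of genus at most one, up to duality and at most three coordinates.
\end{abstract}

\maketitle

\section{Introduction}

A $k$-dimensional subspace $C$ of $\F_q^n$ is an $[n,k]_q$ \textit{maximum distance separable} (MDS) code if no nonzero codeword has $k$ zero coordinates. Equivalently, the columns of a generator matrix form an $n$-\textit{arc} of $\PG(k-1,q)$, that is, a set of $n$ points any $k$ of which are independent. The code is a \textit{generalized Reed--Solomon} (GRS) code if its arc lies on a normal rational curve. Both classes of codes are closed under duality. The following questions go back to Segre \cite{Segre}.

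\begin{problem}\label{prob}
\textup{(I)} How large can an arc of $\PG(k-1,q)$ be? \textup{(II)} When is every $(q+1)$-arc a normal rational curve? \textup{(III)} For which $n$ does every $n$-arc lie on a normal rational curve?
\end{problem}

The MDS conjecture predicts the answer to (I). Ball \cite{Ball} proved it over prime fields. Deng, Feng and Vasil'ev \cite{DFV} proved it for codes with a $2$-transitive permutation group, and asked both for a classification of those codes and for results under weaker symmetry assumptions. After the advances in \cite{Fan,CHeven,CHZ}, a proof of the whole conjecture was given by Chen, Huang, Wu and Zhang \cite{CHWZ}, to which we refer for the history.

As for (II), Han and Duan \cite{HD} showed that $(q+1)$-arcs are normal rational curves in characteristic at least five, and in characteristic three unless $q/3<k\le 2q/3$. For characteristic two see \cite{Even}.

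Much less is known about (III). The classical results \cite{Thas,ST}, surveyed in \cite{BL}, project the arc to a space of small dimension. They need $n-k$ to be close to $q$, and so say nothing about codes of rate $1/2$. For codes that are assumed to come from a curve of fixed genus there are strong length bounds, see \cite{HR,CHsum,DH}. In particular, elliptic curves give the following well-known obstruction in (III).

\begin{example}\label{ex}
Let $Y$ be an elliptic curve such that $Y(\F_q)$ has a subgroup $H$ of index two, and let $P\in Y(\F_q)\setminus H$. For $3\le k\le |H|-4$, embed $Y$ in $\PP^{k-1}$ by the divisor $(k-1)O+P$. Then $k$ points lie on a hyperplane exactly when their sum is $P$, so $H$ is an arc. It lies on no normal rational curve, because its projection from $k-3$ of its points consists of at least seven points of a smooth plane cubic. If $q$ is an odd square, we may take $|Y(\F_q)|=(\sqrt q+1)^2$ by \cite{Waterhouse}, and then $|H|=\frac{q+1}2+\sqrt q$.
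\end{example}

We show that, when $k$ and $n-k$ are not small, no longer examples exist. There is no assumption on the symmetry or the origin of the code, or on the characteristic.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $q_0$ such that the following holds for $q\ge q_0$. If $C$ is an $[n,k]_q$ MDS code with $q^\eps\le k\le n-q^\eps$ and
\[
n>\frac{q+1}{2}+\sqrt q,
\]
then $C$ is a GRS code.
\end{theorem}

This follows from a structure theorem which also covers much shorter codes. A \textit{chord} of a normal rational curve is a tangent line, or a line joining two rational or two conjugate points.

\begin{theorem}\label{thm:structure}
For every $\eps>0$ there are $\delta>0$ and $q_0$ with the following property. Let $A$ be an $n$-arc of $\PG(k-1,q)$, where $q\ge q_0$, $n\ge q^{1-\delta}$ and $q^\eps\le k\le n/2$. Then one of the following holds.
\begin{enumerate}
\item $A$ lies on a normal rational curve.
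\item All but one, two or three points of $A$ lie on a normal rational curve, each remaining point lies on a chord, and $n\le (q+11)/2$.
\item $A$ lies on a rational curve of degree $k$ with a node or a cusp, and $n\le (q+7)/2$.
\item $A$ lies on an elliptic normal curve $Y$, and $n\le |Y(\F_q)|/2$.
\end{enumerate}
\end{theorem}

Together with the classical results for small $k$, we obtain the next statement. For large $q$ it settles the cases of (II) left open in \cite{HD}, and it shows that $q$-arcs extend to normal rational curves in the stated dimensions.

\begin{corollary}\label{cor:segre}
Let $q$ be sufficiently large and $n\ge q-\sqrt q/5$. Suppose that $3\le k\le n-3$ if $q$ is odd, and $5\le k\le n-5$ if $q$ is even. Then every $[n,k]_q$ MDS code is a GRS code.
\end{corollary}

The proofs of the two theorems use neither the MDS conjecture nor Segre's lemma of tangents. We consider the generator matrices of the shortenings of $C$ to a small dimension. Many of them have all their columns in one small set of points. Repeated use of the pigeonhole principle then gives a linear relation among boundedly many of these matrices. Since few points of an arc are independent, two different shortenings must give essentially the same projection of the arc. This is the effect that linearly equivalent divisors have on a curve, and we recover the curve from it.

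Several tools are borrowed. The small sets of points are containers in the spirit of \cite{KW}, a method applied to planar arcs in \cite{BR}. The repeated pairing is that of Blum, Kalai and Wasserman \cite{BKW}, see also \cite{Wagner}. The idea of gaining in a pigeonhole argument by varying the coordinates on which agreement is required appears in \cite{AGL}.

Section~\ref{sec:prelim} contains notation and five general lemmas. In Section~\ref{sec:reduction}, the core of the paper, we show that almost every projection of the arc has many points on a curve of nearly minimal degree. In Section~\ref{sec:curves} we determine these curves and prove the results above. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Let $C$ be an $[n,k]_q$ MDS code with arc $A$. We label the coordinates of $C$ and the points of $A$ by a set $\Omega$. For $V\subseteq\Omega$, let $C(V)$ be the subcode of words vanishing on $V$. We say that $V$ has \textit{corank} $r$ if $|V|=k-r$. Then $C(V)$ has dimension $r$ and is MDS on $\Omega\setminus V$. We fix an $r\times n$ matrix $M_V$ whose rows are a basis of $C(V)$, and write $M_V(i)$ for its $i$th column. This column is zero for $i\in V$. The other columns represent the points of an arc $A_V$ of $\PG(r-1,q)$, labelled by $\Omega\setminus V$. It is the projection of $A$ from the points labelled by $V$.

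Curves are projective and reduced, and irreducible means absolutely irreducible. We use the following standard facts about an irreducible curve $Y\subseteq\PP^{\kappa-1}$ of degree $D$.
\begin{enumerate}
\item[(C1)] $Y$ meets a curve $Z\not\supseteq Y$ in at most $D\deg Z$ points, and has at most $D^2$ singular points.
\item[(C2)] If $Y$ contains $\kappa$ points of an arc, then it is nondegenerate. So $D\ge\kappa-1$, with equality only for a normal rational curve.
\item[(C3)] If moreover $D<2\kappa-2$, then at most $D-\kappa+1$ points of the arc are singular points of $Y$. To see this, intersect $Y$ with a hyperplane through $\kappa-1$ of its arc points, as many as possible being singular.
\end{enumerate}

\begin{lemma}\label{lem:inc}
Given $l\ge1$ lines of $\PG(2,q)$, at most $4q(q+1)^2/l$ points lie on fewer than $l/(2q+2)$ of them.
\end{lemma}
\begin{proof}
Let $\nu(x)$ count the given lines through $x$. Then $\sum\nu=l(q+1)$ and $\sum\nu^2=l^2+lq$. So the mean $\bar\nu$ is at least $l/(q+1)$, and $\sum(\nu-\bar\nu)^2\le lq$.
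\end{proof}

For subspaces of a commutative algebra, a product means the span of the products of their elements. The next lemma is a linear form of Pl\"unnecke's inequality, cf.\ \cite{Lecouvey}, and the proof is that of Petridis \cite{Petridis}.

\begin{lemma}\label{lem:plun}
Let $W$ and $\Phi\ne0$ be finite-dimensional subspaces of a commutative algebra with $\dim W\Phi\le K\dim\Phi$. Then some nonzero $\phi\in\Phi$ satisfies $\dim W^e\phi\le K^e\dim\Phi$ for all $e\ge1$.
\end{lemma}
\begin{proof}
Choose a nonzero subspace $\Psi\le\Phi$ minimizing $K'=\dim W\Psi/\dim\Psi$, so that $K'\le K$. We claim that $\dim W\Psi U\le K'\dim\Psi U$ for every finite-dimensional subspace $U$. Adjoin an element $y$ to $U$, and put $Z=\{\psi\in\Psi:\psi y\in\Psi U\}$. Then $\dim\Psi U$ grows by $\dim\Psi-\dim Z$, while $\dim W\Psi U$ grows by at most $\dim W\Psi-\dim WZ\le K'(\dim\Psi-\dim Z)$. The claim follows by induction. It gives $\dim W^e\Psi\le K^e\dim\Psi$, so any nonzero $\phi\in\Psi$ will do.
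\end{proof}

\begin{lemma}\label{lem:hilb}
Let $P\subseteq\PG(r-1,q)$, and suppose that the forms of degree $e$, evaluated at representatives of the points of $P$, span a space of dimension less than $\binom{e+2}2$. Then all but at most $3e^4$ points of $P$ lie on a possibly empty curve of degree at most $e^2$ whose irreducible components are defined over $\F_q$.
\end{lemma}
\begin{proof}
Let $t=(t_{al})$ be a $3\times r$ matrix of indeterminates and $K=\overline{\F}_q(t)$. The points $tu$, $u\in P$, of $\PP^2(K)$ are distinct. By hypothesis there is a nonzero polynomial in $\overline{\F}_q[y_1,y_2,y_3,t]$, homogeneous of degree $e$ in $y$, which vanishes at all of them. Let $G$ be an irreducible factor, of degree $d\ge1$ in $y$, which vanishes at more than $d^2$ of them. Differentiating the identity $G(tu,t)=0$ at such a point gives
\begin{equation}\label{eq:diff}
\frac{\partial G}{\partial t_{al}}(tu,t)+u_l\frac{\partial G}{\partial y_a}(tu,t)=0.
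\end{equation}
By Gauss's lemma and B\'ezout's theorem, a nonzero partial derivative of $G$ has at most $d^2$ common zeros with $G$ in $\PP^2(\overline K)$. If all $\partial G/\partial y_a$ were zero, then by \eqref{eq:diff} so would be all $\partial G/\partial t_{al}$, and $G$ would be a $p$th power, where $p$ is the characteristic. So some $\partial G/\partial y_a$ is nonzero. By \eqref{eq:diff}, all but $d^2$ of the points $u$ in question lie in the image of the plane curve $G=0$ under the map $(\partial G/\partial t_{al})_l$. The closure of this image consists of a curve of degree at most $d^2$ and at most $d$ points.

Taking all factors into account, we get a curve over $\overline K$ of degree at most $e^2$ missing at most $e^2+e$ points of $P$. A component not defined over $\F_q$ differs from its conjugate under $z\mapsto z^q$, which contains all its $\F_q$-points. By (C1), discarding these components loses at most $e^4$ points.
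\end{proof}

\begin{lemma}\label{lem:birat}
Let $Y\subseteq\PP^{\kappa-1}$ be an irreducible nondegenerate curve over $\F_q$ of degree $D$, with $\kappa>\log_2D+4$. An arc contains at most $1+\log_2D$ points $z$ such that the projection from $z$ is not birational on $Y$.
\end{lemma}
\begin{proof}
The projection from $z$ is inseparable only if $z$ is on all tangent lines, which holds for at most one $z$. Suppose that $s=\lfloor\log_2D\rfloor+1$ independent points $z_1,\dots,z_s$ give separable projections of degree at least two. Call a point of $Y$ over a large algebraically closed field generic if it is not defined over $\overline\F_q$. The line joining $z_i$ to a generic point contains a second generic point. Start with one generic point $P$, and for $i=1,\dots,s$ apply this to all points found so far. This gives $2^s>D$ distinct points of $Y$ in the proper subspace $\la P,z_1,\dots,z_s\ra$, which is impossible.
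\end{proof}

Sharper forms of the last lemma are known, see \cite{HR,CHsum}.

\begin{lemma}\label{lem:sums}
Let $G$ be an abelian group of sufficiently large order $N$. Let $B\subseteq G$ satisfy $|B|>N/2$, and suppose that $\min\{d,|B|-d\}\ge(\log N)^2$. Then every element of $G$ is a sum of $d$ distinct elements of $B$.
\end{lemma}
\begin{proof}
If a coset of a subgroup of index two contains more than $N/3$ elements of $B$, let $H$ be that subgroup and $B_0$ the set of those elements. Otherwise let $H=G$ and $B_0=B$. Let $B_1$ be obtained from $B_0$ by deleting at most $N/12$ elements. In the first case $B_1-B_1=H$. In the second case $B_1-B_1$ generates $G$ and has more than $N/3$ elements, so its Cayley graph has diameter at most five.

For $\Sigma\subseteq H$, the function $x\mapsto|(\Sigma+x)\setminus\Sigma|$ on $H$ is subadditive and has mean $|\Sigma|(1-|\Sigma|/|H|)$. It is therefore at least a fifth of this mean at some $x\in B_1-B_1$. So we can successively choose $O(\log N)$ disjoint pairs in $B_0$ such that the sums with one term from each pair fill a coset of $H$. If $H\ne G$, add one more pair from $B$ meeting both cosets. The sums now fill $G$, and we pad them to $d$ terms with a fixed set of unused elements.
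\end{proof}

\section{Reduction to curves of small degree}\label{sec:reduction}

If Theorem~\ref{thm:structure} fails for some $\eps$, there is a sequence of counterexamples with $q\to\infty$ and $n\ge q^{1-o(1)}$. So throughout this and the next section we consider a sequence of arcs $A$, with codes $C$, such that
\[
q\to\infty,\qquad q^{1-o(1)}\le n\le 2q,\qquad q^\eps\le k\le n/2,
\]
and all assertions are for sufficiently large $q$. The bound $n\le2q$ holds because projecting to a line gives $n-k+2\le q+1$. Every $A_V$ has at least $n/2$ points.

\begin{proposition}\label{prop:curve}
For every $\beta\in(0,\eps]$ there is $\alpha\in(0,\beta)$ such that the following holds whenever $r=q^{\alpha+o(1)}$. For all but a proportion $q^{-5}$ of the sets $V$ of corank $r$, all but $o(n)$ points of $A_V$ lie on a curve of degree at most $q^\beta$ whose components are defined over $\F_q$.
\end{proposition}

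To prove this, fix a power of two $h\ge2^{10}$ such that $\gamma=16/h\le\beta/4$, and put $\alpha=h^{-3}$. For $r=q^{\alpha+o(1)}$ we set
\[
N=qr^3,\quad m=h^2r^5,\quad j=2m+\frac{2m}h,\quad k_0=\lceil q^\gamma\rceil,\quad b_1=j,\quad b_2=j+k_0-m.
\]

\begin{lemma}\label{lem:cont}
There is a collection of at most $q^{2r^4}$ subsets of $\PG(r-1,q)$, each of size at most $N$, such that for every $V$ of corank $r$ the arc $A_V$ lies in one of them.
\end{lemma}
\begin{proof}
Put $B=A_V$, $a=|B|$ and $\tau=r/(a-r)=q^{-1+\alpha+o(1)}$. If $T\subseteq B$ is independent and $z\in\la T\ra$, the \textit{support} of $z$ is the least subset of $T$ whose span contains $z$. For a point $z$, for $u\in\{2,3\}$ and for a random $(r-u)$-subset $T$ of $B$, we have
\begin{equation}\label{eq:supp}
\Pr\bigl[z\in\la T\ra\text{ with support of size at least }u\bigr]\le\tau^u.
\end{equation}
Indeed, delete $u$ points of the support from each such $T$. Two sets with the same remainder have an independent union, hence the same support, and so they are equal. Thus there are at most $\binom a{r-2u}$ such sets.

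Next let $\lambda$ be a line and $T$ a random $(r-3)$-subset of $B$. Then
\begin{equation}\label{eq:line}
\Pr\bigl[\lambda\cap\la T\ra\ne\emptyset\bigr]\le
\begin{cases}2\tau&\text{always},\\ (q+1)\tau^3+6\tau^2&\text{if }\lambda\cap B=\emptyset.\end{cases}
\end{equation}
For the first bound, choose the points of $T$ one at a time. The span of $\lambda$ and the earlier points contains at most two further points of $B$. The second bound follows from \eqref{eq:supp}, since at most six secants of $B$ meet $\lambda$. Indeed, if two secants meet $\lambda$, then $\lambda$ lies in the span of four points of $B$, and every secant meeting $\lambda$ joins two of these.

Let $Q$ be the set of points outside $B$ which lie in the span of a random $(r-1)$-subset of $B$ with probability less than $1/(4q+4)$. We claim that $|Q|\le N/2$. Suppose not. Choose $x,y\in Q$ and an $(r-3)$-subset $T$ of $B$ independently at random. Let $\pi$ be the probability that $x,y\notin\la T\ra$ and that they have the same image under projection from $T$ to the plane. By Markov's inequality, with probability at least $1/2$ the image of $x$ exists and lies on less than a proportion $1/(2q+2)$ of the secants of the projected arc. By Lemma~\ref{lem:inc} there are at most $q^{1+o(1)}$ such points of the plane. So $\pi\ge q^{-1-o(1)}$ by the Cauchy--Schwarz inequality.

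For an upper bound, join two points of $Q$ if their line meets $B$. A common neighbour $y$ of distinct $x_1,x_2$ off the line $x_1x_2$ is determined by points $t_i\in B$ on the lines $x_iy$, and $t_2$ lies in the plane $\la x_1,x_2,t_1\ra$. Hence $x_1,x_2$ have at most $q+1+3a\le8q$ common neighbours. By the Cauchy--Schwarz inequality, $x$ and $y$ are joined with probability at most $3(q/|Q|)^{1/2}\le5r^{-3/2}$. Now \eqref{eq:line} gives
\[
\pi\le|Q|^{-1}+10\tau r^{-3/2}+(q+1)\tau^3+6\tau^2\le q^{-1-\alpha/2+o(1)}.
\]
This contradiction proves the claim.

Let $x\notin B\cup Q$. Call an $(r-1)$-subset $T$ of $B$ good if $x\in\la T\ra$ with support $T$. By \eqref{eq:supp}, the proportion $\omega$ of good sets is at least $1/(4q+4)-r\tau^2\ge1/(5q)$. Two distinct good sets cannot share $r-2$ points, since their union would be independent. Let $Z$ count the good subsets of a random $2r$-subset of $B$, and put $M=\binom{2r}{r-1}\ge a$. Then $\mathbb EZ=\omega M$ and $\mathbb EZ^2\le\omega M(1+M/(a-2r))$. Therefore $\Pr[Z>0]\ge\omega(a-2r)/2\ge q^{-o(1)}$.

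The union of $r^2$ independent random $2r$-subsets thus fails to contain a good set with probability less than $q^{-r}$. So there is $B_0\subseteq B$ with $|B_0|\le2r^3$ such that every $x\notin B\cup Q$ is on a hyperplane spanned by points of $B_0$. Let $\Gamma$ consist of $B_0$ and all points on no such hyperplane. Then $B\subseteq\Gamma\subseteq B\cup Q$, so $|\Gamma|\le N$. The set $\Gamma$ depends only on $B_0$, for which there are at most $q^{2r^4}$ possibilities.
\end{proof}

Two distinct sets $V,V'$ of corank $r$ are \textit{$b$-twins} if $M_V(i)$ and $M_{V'}(i)$ are linearly dependent for all but at most $n/b^3$ labels $i$.

\begin{lemma}\label{lem:span}
Let $b\ge1$ and $|\Gamma|\le N$. Let $\cS$ be a family of sets $V$ of corank $r$ with $A_V\subseteq\Gamma$, whose matrices $M_V$ span a space of dimension at most $d$. If $|\cS|>(r^5b^3)^d$, then $\cS$ contains a pair of $b$-twins.
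\end{lemma}
\begin{proof}
Put $\Lambda=r^5b^3$. Choose a nonempty $\cT\subseteq\cS$ maximizing $|\cT|\Lambda^{-d(\cT)}$, where $d(\cT)$ is the dimension of the span of its matrices. The maximum exceeds $1$, so $|\cT|\ge2$. Let $H_i=\la M_V(i):V\in\cT\ra$ and $\rho_i=\dim H_i$. Requiring the $i$th column to lie in a given one-dimensional subspace $x$ of $H_i$ imposes $\rho_i-1$ independent conditions on the span of the matrices. By maximality,
\begin{equation}\label{eq:spread}
|\{V\in\cT:M_V(i)\in x\}|\le\Lambda^{1-\rho_i}|\cT|.
\end{equation}
Summing over $x\in\Gamma$ gives $\Lambda^{\rho_i-1}\le N$, so $\rho_i<r$.

Let $I=\{i:\rho_i\ge2\}$. We count the tuples $(V,i,V',i')\in(\cT\times I)^2$ such that $M_V(i)$ and $M_{V'}(i')$ are nonzero and proportional. By \eqref{eq:spread}, at least half of the pairs in $\cT\times I$ give nonzero columns. So there are at least $|\cT|^2|I|^2/(4N)$ tuples. On the other hand, given $V$ and $i'$ there are fewer than $r$ choices of $i$, because $H_{i'}$ is a proper subspace and $A_V$ is an arc. There are then at most $|\cT|/\Lambda$ choices of $V'$ by \eqref{eq:spread}. Hence $|I|\le4rN/\Lambda\le n/b^3$, and any two members of $\cT$ are $b$-twins.
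\end{proof}

A subset $J$ of $V$ is \textit{$b$-free} if no $b$-twin of $V$ contains $V\setminus J$. We call $V$ \textit{rigid} if, for both $b=b_1$ and $b=b_2$, at least two thirds of the $b$-subsets of $V$ are $b$-free. The next result is the main step of the paper.

\begin{proposition}\label{prop:rigid}
The proportion of rigid sets among the sets of corank $r$ is less than $q^{-5}$.
\end{proposition}
\begin{proof}
Suppose not. By Lemma~\ref{lem:cont} there are a set $\Gamma$ of at most $N$ points and a family $\cS_0$ of rigid sets, of density at least $q^{-5-2r^4}$, with $A_V\subseteq\Gamma$ for all $V\in\cS_0$.

\smallskip\noindent\textit{Step 1: test labels.} For independent random $V,V_0\in\cS_0$, the mean of $|A_V\cap A_{V_0}|$ is at least $n^2/(4N)$. Let $E$ be a random set of $8hm$ labels. By convexity, with probability at least $(n/(8N))^{8hm}\ge r^{-32hm}$ the set $E$ avoids $V$ and labels points of $A_V$ that lie in $A_{V_0}$. We may therefore fix $E$, an arc $B=A_{V_0}$ and a family $\cS\subseteq\cS_0$ such that
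\begin{equation}\label{eq:test}
M_V(i)\text{ represents a point of }B\quad\text{for all }V\in\cS,\ i\in E,
\end{equation}
and such that $\cS$ has density $\theta\ge r^{-33hm}$ among all sets of corank $r$. Losses of this size are affordable, since our choice of $\alpha$ gives
\begin{equation}\label{eq:loss}
r^{40hm}\le q^{m/h}.
\end{equation}

Call $V,V'\in\cS$ \textit{close} if their columns are proportional at $4m$ or more labels of $E$. We need the following bound.
\begin{enumerate}
\item[$(*)$] Let $V\in\cS$ and $T\subseteq V$ with $k-|T|\le4m$. At most $2^{8hm}(r^5b^3)^{4m}$ members of $\cS$ contain $T$, are close to $V$, and have no $b$-twin containing $T$.
\end{enumerate}
Indeed, a matrix with rows in $C(T)$ is determined by any $4m$ of its columns in $E$. So the members containing $T$ whose columns are proportional to those of $M_V$ on a given $4m$-subset of $E$ span a space of dimension at most $4m$. Lemma~\ref{lem:span} now gives $(*)$.

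\smallskip\noindent\textit{Step 2: a large family with no close pairs.} Choose greedily a family $\cF$ of $m$-subsets of $\{1,\dots,k_0\}$ with $|F\setminus F'|>m/2$ for distinct members. We obtain
\[
|\cF|\ge\binom{k_0}m2^{-m}k_0^{-m/2}\ge q^{8m/h}r^{-6m}.
\]
Order $\Omega$ at random. Let $U$ consist of the first $k-r-j+m$ labels and $U_0\subseteq U$ of the first $k_0$ labels, and regard $\cF$ as a family of subsets of $U_0$. For $F\in\cF$ and a $j$-subset $S$ of $\Omega\setminus U$, the set
\[
V=V(F,S)=(U\setminus F)\cup S
\]
has corank $r$. Call it \textit{admissible} if $V\in\cS$, the subset $S$ is $b_1$-free, and the subset $(U_0\setminus F)\cup S$ is $b_2$-free. Choose $F$ and $S$ at random as well. Then $V$ is uniformly distributed, and given $V$ each of these two subsets is uniformly distributed among the subsets of its size. By rigidity, $V$ is admissible with probability at least $\theta/3$.

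We bound the probability that $V\in\cS$ is close to some admissible $V'=V(F',S')$ with $F'\ne F$. Fix the two members of $\cF$, put $T=U\setminus(F\cup F')$, and condition on $V$ and $T$. We have $k-|T|\le r+j+m\le4m$. An admissible $V'$ contains $T$ and has no $b_2$-twin containing $T$. So it belongs to a list, determined by $V$ and $T$, whose size is bounded by $(*)$. Moreover $V'\setminus T$ contains $F\setminus F'$, which is still a uniformly random subset of $\Omega\setminus V$ of size more than $m/2$. Since $r^5b_2^3\le q^{4\gamma}$ and $\gamma\le1/64$, the probability is at most
\[
|\cF|\,2^{8hm}(r^5b_2^3)^{4m}(8m/n)^{m/2}\le q^{(17\gamma+3\alpha-1/2)m}\le q^{-m/5}<\theta/12.
\]

Hence we can fix an ordering for which at least a proportion $\theta/4$ of the sets $V(F,S)$ are admissible and are close to no admissible set with a different $F$. By $(*)$ with $T=U\setminus F$ and $b=b_1$, each of them is close to at most $2^{8hm}r^{84m}$ admissible sets with the same $F$. Also $\binom{n-|U|}j\ge q^jr^{-18m}$. A greedy choice now gives a family $\cT\subseteq\cS$ of sets $V(F,S)$, no two of them close, with
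\begin{equation}\label{eq:size}
|\cT|\ge|\cF|\,q^{2m+2m/h}r^{-34hm}\ge q^{2m+10m/h}r^{-35hm}.
\end{equation}

\smallskip\noindent\textit{Step 3: a short linear relation.} A column of $\pm M_V$ with $V\in\cT$ takes one of at most $qN=q^2r^3$ values. Classify the members of $\cT$ by $F$ and by the columns of $M_V$ on $F$. There are at most $|\cF|(q^2r^3)^m\le|\cT|/2$ classes, by \eqref{eq:loss} and \eqref{eq:size}. So we can form at least $|\cT|/4$ disjoint pairs $V,V'$ within classes. Each difference $M_V-M_{V'}$ vanishes on the whole of $U$. This holds for every $F$, so differences with different $F$ can now be combined.

Put $\ell=m+4m/h$. Fix disjoint sets $Z_s\subseteq\Omega\setminus U$ of size $\ell/2^s$, for $1\le s\le\log_2h$. Suppose that we have at least $|\cT|/4^s$ signed sums of $2^s$ matrices $M_V$, all vanishing on $U\cup Z_1\cup\dots\cup Z_{s-1}$, with no $V\in\cT$ used twice. Their restrictions to $Z_s$ take at most
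\[
(q^2r^3)^\ell\le q^{2m+8m/h}r^{6m}\le q^{-m/h}|\cT|
\]
values. Pairing sums with equal restrictions and subtracting gives the same situation for $s+1$.

At the end we have a signed sum of $2h$ matrices $M_{V_1},\dots,M_{V_{2h}}$, with distinct $V_s\in\cT$, whose number of zero columns is at least
\[
|U|+\ell(1-1/h)=k-r+(h-4)r^5\ge k.
\]
Its rows lie in $C$, so the sum is zero. Any $2h$ distinct points of $B$ are independent. By \eqref{eq:test}, for each $i\in E$ the column $M_{V_1}(i)$ is therefore proportional to $M_{V_s}(i)$ for some $s\ne1$. One value of $s$ occurs for at least $|E|/(2h)=4m$ labels. Then $V_1$ and $V_s$ are close, which contradicts the choice of $\cT$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
By Proposition~\ref{prop:rigid}, it suffices to treat a set $V$ that is not rigid. For some $b\in\{b_1,b_2\}$, at least a third of the $b$-subsets of $V$ contain $V\setminus V'$ for a $b$-twin $V'$. Remove an element of $V\setminus V'$ from each of these subsets. Some $(b-1)$-set $J$ is obtained at least $(|V|-b+1)/(3b)\ge24b^2$ times, since $k\ge q^{4\gamma}$. So there are a set $I\subseteq V\setminus J$ of size $24b^2$ and $b$-twins $V_a$ of $V$, for $a\in I$, with
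\[
a\in V\setminus V_a\subseteq J\cup\{a\}.
\]
The matrices $M_{V_a}$ are linearly independent, because only $M_{V_a}$ has a nonzero column at $a$. Their rows lie in $C'=C(V\setminus(I\cup J))$, and $\dim C'\le24b^2+2b$.

Delete at most $24n/b$ labels from $\Omega\setminus V$ to get a set $\Omega'$ on which $M_{V_a}(i)=f_a(i)M_V(i)$ for all $a\in I$, with suitable functions $f_a$. In the algebra $\F_q^{\Omega'}$, let $\Phi$ be the span of the $f_a$ and let $W$ be the restriction of $C(V)$. A nontrivial combination of the $f_a$ has fewer than $\dim C'$ zeros, since the same combination of the $M_{V_a}$ has a nonzero row in $C'$. In particular $\dim\Phi=24b^2$. Moreover $W\Phi$ lies in the restriction of $C'$, so $\dim W\Phi\le(1+1/e)\dim\Phi$, where $e=12b$.

Lemma~\ref{lem:plun} gives a nonzero $\phi\in\Phi$ with $\dim W^e\phi\le72b^2<\binom{e+2}2$. Apply Lemma~\ref{lem:hilb} to the points of $A_V$ with labels in $\Omega'$ at which $\phi\ne0$. We get a curve of degree at most $144b^2\le q^\beta$ which misses $24n/b+O(b^4)=o(n)$ points of $A_V$.
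\end{proof}

The degree in Proposition~\ref{prop:curve} is much larger than $r$. We reduce it by using the proposition at two different coranks.

\begin{proposition}\label{prop:small}
There is a positive $\alpha<\min\{\eps,10^{-3}\}$ such that the following holds whenever $r=q^{\alpha+o(1)}$. For all but a proportion $3q^{-5}$ of the sets $V$ of corank $r$, some irreducible curve over $\F_q$ of degree at most $r+q^{\alpha/5}$ contains at least $q^{0.995}$ points of $A_V$.
\end{proposition}
\begin{proof}
Let $\alpha$ and $\alpha'$ be given by Proposition~\ref{prop:curve} for $\beta=\min\{\eps,10^{-3}\}$ and $\beta'=\alpha/5$ respectively, and put $r'=\lceil q^{\alpha'}\rceil$. For all but a proportion $3q^{-5}$ of the sets $V$, the conclusion of that proposition holds for $V$ with $\beta$, and for at least half of the sets $V'\supseteq V$ of corank $r'$ with $\beta'$. Fix such a $V$. Call a component of its curve large if it contains at least $q^{0.995}$ points of $A_V$. The large components are nondegenerate, and together they contain all but $o(n)$ points of $A_V$.

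Choose the labels of $V'\setminus V$ at random one at a time, projecting from each in turn. By (C1) and Lemma~\ref{lem:birat}, with probability $1-O(rq^{3\beta}/n)$ every step is birational on the current image of every large component, and no centre is a singular point of such an image. Each step then lowers the degree by at most one. Fix such a $V'$ for which all but $o(n)$ points of $A_{V'}$ lie on a curve $Z$ of degree at most $q^{\beta'}$. The image of some large component $Y$ shares at least $n/(3q^\beta)$ points with $Z$, so it lies in $Z$ by (C1). Thus $\deg Y\le q^{\beta'}+r-r'$.
\end{proof}

\section{Curves of small degree}\label{sec:curves}

From now on $\alpha$ is as in Proposition~\ref{prop:small}. We first bound the degree of a curve carrying a large arc. We then find one curve for the whole of $A$, and finally treat its two possible degrees.

\subsection{The degree of the curve}

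\begin{lemma}\label{lem:degree}
Let $X$ be a smooth irreducible curve over $\F_q$, let $\cL$ be a line bundle of degree $D$, and let $W\le H^0(\cL)$ be base-point-free of dimension $\kappa\ge q^\alpha$, where $D\le\kappa+q^{\alpha/4}$. Suppose that $\cA\subseteq X(\F_q)$ has at least $\kappa+q^{0.99}$ points, and that no nonzero member of $W$ vanishes at $\kappa$ of them. Then $D\le\kappa$.
\end{lemma}
\begin{proof}
The map defined by $W$ is injective on $\cA$. As in (C3), at most $D-\kappa+1$ of its fibres through points of $\cA$ have degree greater than one. For any other $P\in\cA$ we may pass to $\cL(-P)$, $W\cap H^0(\cL(-P))$ and $\cA\setminus\{P\}$. This lowers $D$, $\kappa$ and $|\cA|$ by one. So we may assume that $\kappa=\lceil q^\alpha\rceil$.

By Clifford's theorem $\cL$ is nonspecial. Let $g$ be the genus of $X$ and $c$ the codimension of $W$. Then $\sigma:=g+c+1=D-\kappa+2\le q^{\alpha/4}+2$. The class number $h_X$ is at most $(\sqrt q+1)^{2g}\le q^{2g}$.

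Call a functional in $W^\perp\le H^0(\cL)^*$ \textit{short} if it vanishes on $H^0(\cL(-\fm))$ for some effective divisor $\fm$ over $\F_q$ of degree at most $21\sigma$. Let $Z$ be the span of the short functionals, $c_0=\dim Z$, and $W_0=Z^\perp\ge W$. There is a nonzero effective divisor $\fM$ of degree at most $21\sigma^2$ with $H^0(\cL(-\fM))\le W_0$.

Let $\cA_D$ be the set of all rational points of $X$ outside $\fM$, so that $|\cA_D|=(1+o(1))q$. Let $\cA_1,\dots,\cA_{D-1}$ be disjoint subsets of $\cA\cap\cA_D$ of size $\lceil q^{0.9}\rceil$. Choose $P_i\in\cA_i$ independently at random and put $\Delta=P_1+\dots+P_D$. Define a measure on $H^0(\cL)$ by
\[
\mu(0)=0,\qquad\mu(w)=\Pr[\Delta=\operatorname{div}w]/(q-1)\quad(w\ne0).
\]
It suffices to show that $\mu(W)>0$, since then a nonzero member of $W$ has $D-1$ distinct zeros in $\cA$.

\smallskip\noindent\textit{Step 1: the measure of $W_0$.} Let $G$ be the ray class group of degree zero modulo $\fM$, so that $|G|\le q^{23\sigma^2}$. Fix $P_0\in\cA_D$, and write $\chi(P)=\chi(P-P_0)$ for a character $\chi$ of $G$. For $\chi\ne1$, Weil's bound \cite[Chapter~9]{Rosen} states that
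\[
\Bigl|\sum_{P\in\cA_D}\chi(P)\Bigr|\le(2g+\deg\fM)\sqrt q\le q^{0.6}.
\]
Suppose that $M$ characters have mean of absolute value at least $1/2$ on a given $\cA_i$. Add them with suitable phases and apply the Cauchy--Schwarz inequality. This gives $M^2|\cA_i|/4\le2qM+q^{0.6}M^2$, so $M=O(q^{0.1})$. For these characters we use the factor $i=D$ in the product below, and for all others the factors $i<D$. Thus
\[
\sum_{\chi\ne1}\prod_{i=1}^D|\mathbb E\chi(P_i)|\le O(Dq^{0.1}q^{-0.4})+q^{23\sigma^2}2^{1-D}=o(1).
\]
So $\Delta$ lies in each ray class of degree $D$ with probability at least $1/(2|G|)$.

By the Riemann--Roch theorem, $H^0(\cL)$ maps onto $R=H^0(\cL|_\fM)$. Let $R^\times$ be the set of nowhere vanishing elements of $R$. Then $|G|=h_X|R^\times|/(q-1)$. The sections above a given element of $R^\times$ correspond bijectively to the effective divisors in one ray class, so they have measure at least $1/(2h_X|R|)$. The image of $W_0$ has $q^{-c_0}|R|$ elements. At least half of them lie in $R^\times$, because $W_0$ is base-point-free and $\deg\fM\le q/2$. Hence
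\begin{equation}\label{eq:mainterm}
\mu(W_0)\ge q^{-c_0}/(4h_X).
\end{equation}

\smallskip\noindent\textit{Step 2: the other functionals.} Fix a nontrivial additive character $\psi$ of $\F_q$ and put $\hat\mu(z)=\sum_w\mu(w)\psi(z(w))$. We claim that
\begin{equation}\label{eq:error}
|\hat\mu(z)|\le h_Xq^{1-6\sigma}\qquad\text{for }z\in W^\perp\setminus Z.
\end{equation}
Write $\Delta=\Delta_1+\Delta_2$, where $\Delta_1$ is the sum of the first $D_1=\lfloor D/3\rfloor$ points. For each of the $h_X$ classes $\cL_1$ of degree $D_1$, put $\cL_2=\cL\otimes\cL_1^{-1}$, and define $\mu_i$ on $H^0(\cL_i)$ from $\Delta_i$ in the same way as $\mu$. Then $\hat\mu(z)$ is the sum over $\cL_1$ of
\begin{equation}\label{eq:bilin}
\sum_{w_1,w_2}\mu_1(w_1)\mu_2(w_2)\psi(z(w_1w_2)).
\end{equation}
Let $\rho$ be the rank of the bilinear form $z(w_1w_2)$, and let $K\le H^0(\cL_1)$ be its left kernel.

Suppose that $\rho<20\sigma$. Since $\dim K=D_1+1-g-\rho$, the base divisor $\fm$ of $K$ has degree at most $\rho+g\le21\sigma$. As $q>D_1$, two members of $K$ have common zero divisor exactly $\fm$. They give an exact sequence
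\[
0\to\cL_2\otimes\cL_1^{-1}(\fm)\to\cL_2^{\oplus2}\to\cL(-\fm)\to0.
\]
The first bundle has degree greater than $2g-2$, so $K\cdot H^0(\cL_2)=H^0(\cL(-\fm))$. Then $z$ is short, a contradiction. So $\rho\ge20\sigma$.

A coset of $K$ spans a space $H$ of dimension at most $D_1+2-\rho$. If $\Delta_1$ is the divisor of a member of $H$, then the chain of spaces $H\cap H^0(\cL_1(-P_1-\dots-P_i))$ never reaches zero. So it is stationary in at least $\rho-1$ of its $D_1$ steps. While the space is nonzero, a step is stationary for at most $D$ choices of the next point. Hence each coset of $K$ has $\mu_1$-measure at most $(D^2q^{-0.9})^{\rho-1}\le q^{-0.8(\rho-1)}$. The same holds for $\mu_2$ and the right kernel.

Now pass to the quotients by the two kernels. By the Cauchy--Schwarz inequality and Parseval's identity, \eqref{eq:bilin} has absolute value at most $q^{\rho/2}q^{-0.8(\rho-1)}\le q^{1-6\sigma}$. This proves \eqref{eq:error}.

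Finally, \eqref{eq:mainterm} and \eqref{eq:error} give
\[
\mu(W)=q^{-c}\sum_{z\in W^\perp}\hat\mu(z)\ge q^{c_0-c}\mu(W_0)-h_Xq^{1-6\sigma}\ge\frac{q^{-c}}{4h_X}-h_Xq^{1-6\sigma}>0.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:degree}
Let $B$ be an arc of $\PG(\kappa-1,q)$ with $\kappa\ge q^\alpha+2$. Let $Y$ be an irreducible curve over $\F_q$ of degree at most $\kappa+q^{\alpha/5}$ containing at least $\kappa+2q^{0.99}$ points of $B$. Then either $\deg Y=\kappa$ and $B\subseteq Y$, or $Y$ is a normal rational curve and $|B\setminus Y|\le3$.
\end{corollary}
\begin{proof}
Let $\cA$ be the set of nonsingular points of $Y$ in $B$, viewed on the normalization. By (C3) it has at least $\kappa+q^{0.99}$ points. Let $T\subseteq B\setminus Y$ have at most two points, and suppose that $\la T\ra$ misses $Y$ over $\overline\F_q$. Lemma~\ref{lem:degree}, applied to the hyperplanes through $T$, gives $\deg Y\le\kappa-|T|$.

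Hence $\deg Y\le\kappa$. If $B\not\subseteq Y$, then by (C2) the curve $Y$ is a normal rational curve, and it meets the line joining any two points of $B\setminus Y$. Four points of $B\setminus Y$ would give six distinct points of $Y$ in a three-dimensional projective subspace. This is impossible, since any six points of $Y$ are independent.
\end{proof}

\subsection{A curve through the whole arc}

\begin{proposition}\label{prop:glue}
Some irreducible curve $Y$ over $\F_q$ of degree at most $k$ contains all but at most seven points of $A$.
\end{proposition}
\begin{proof}
Put $r=\lceil q^\alpha\rceil+2$. A set $V$ of corank $r$ has at most $q^4$ subsets $J$ with $|J|\le4$. By averaging, we can choose $V$ so that Proposition~\ref{prop:small} applies to all these sets $V\setminus J$. By Corollary~\ref{cor:degree}, all but at most three points of $A_{V\setminus J}$ lie on an irreducible curve $Y_J$ of degree $r+|J|-1$ or $r+|J|$. For $J\subseteq J'$, the natural projection maps $Y_{J'}$ onto $Y_J$ by (C1). It is birational since $2(r-1)>r+4$. So all the $Y_J$ have the same normalization $X$.

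Fix a nonzero $c_0\in C(V)$. For $c\in C(V\setminus J)$ with $|J|\le4$, the ratio $c/c_0$ of linear forms defines a function $\tilde c\in\F_q(X)$, independent of $J$. Since $C/C(V)$ is the direct sum of the lines $C(V\setminus\{a\})/C(V)$, $a\in V$, the map $c\mapsto\tilde c$ extends linearly to $C$. It defines a morphism $\varphi:X\to\PP^{k-1}$, birational onto its image $Y$.

At most three labels $i\notin V$ have the property that the point $i$ of $A_{V\setminus\{a\}}$ is off $Y_{\{a\}}$ for some $a\in V$. Indeed, four such labels would all be off one curve $Y_J$ with $|J|\le4$. By (C3), at most one label gives a singular point of $Y_\emptyset$. For any other $i\notin V$, a unique point $P_i\in X$ lies above the point $i$ of $Y_\emptyset$, and it must map to the point $i$ of every $Y_{\{a\}}$. Hence $\varphi(P_i)$ is the point $i$ of $A$. So $Y$ contains at least $n-k+r-4\ge k$ points of $A$, and $\deg Y\ge k-1$.

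For any $J\subseteq V$, let $G_J$ be the least divisor bounding the poles of all $\tilde c$ with $c\in C(V\setminus J)$. Then $G_{J\cup J'}=\max\{G_J,G_{J'}\}$ and $\deg G_V=\deg Y$, and $\deg G_J=\deg Y_J$ for $|J|\le4$. If some $a_0\in V$ has $\deg G_{\{a_0\}}=\deg G_\emptyset+2$, put $J_0=\{a_0\}$; otherwise put $J_0=\emptyset$. In both cases $G_{J_0\cup\{a\}}=G_{J_0}+Q_a$ for all $a\in V\setminus J_0$, where $Q_a$ is zero or a rational point. If $\nu$ distinct points occur among the $Q_a$, then
\[
k-1\le\deg Y=\deg G_{J_0}+\nu\le r+|J_0|+\nu\le k.
\]
In particular $\nu\ge|V\setminus J_0|-1$. So for all but at most two $a\in V\setminus J_0$, the divisor $Q_a$ is a point that occurs only once. For such $a$ we have $G_{V\setminus\{a\}}=G_V-Q_a$. Thus every linear form in $C(\{a\})$ vanishes at $\varphi(Q_a)$, which is therefore the point $a$ of $A$. Altogether $Y$ misses at most $4+1+2$ points of $A$.
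\end{proof}

By Corollary~\ref{cor:degree}, either $\deg Y=k-1$ and $|A\setminus Y|\le3$, or $\deg Y=k$ and $A\subseteq Y$.

\subsection{The case $\deg Y=k-1$}

\begin{lemma}\label{lem:chord}
Let $d\ge q^\alpha$, and let $\cA\subseteq\PG(1,q)$ have at least $d+q^{0.99}$ points. Let $z$ be a linear functional on the binary forms of degree $d$ over $\F_q$ which is not a multiple of an evaluation. Suppose that $z(f)\ne0$ for every nonzero $f$ with $d$ distinct zeros in $\cA$. Then $z$ vanishes on all multiples of some nonzero quadratic form, and $|\cA|\le(q+5)/2$.
\end{lemma}
\begin{proof}
Say that a nonzero form annihilates $z$ if $z$ vanishes on its multiples, and suppose that no quadratic form does. If $d\ge5$, then up to scalars at most one cubic annihilates $z$, because two independent cubics generate all multiples of their greatest common divisor in degree $d$. For $P\in\cA$, let $l_P$ be a linear form vanishing at $P$. If a quadratic annihilates the functional $f\mapsto z(l_Pf)$, then $l_P$ divides that cubic. So for a suitable $P$ we may pass to this functional and to $\cA\setminus\{P\}$.

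Repeating this, we reach $d=4$ with at least $q^{0.99}$ points left. Now $z(ff')$ is a nondegenerate pairing on quadratic forms. Split the remaining points into two halves. The quadratics with two distinct zeros in the first half give at least $q^{1.98}/9$ points of $\PG(2,q)$. Through the pairing, those of the second half give at least $q^{1.98}/9$ lines. None of the points is on any of the lines, contrary to Lemma~\ref{lem:inc}.

So some quadratic $Q$ annihilates $z$. Choose an affine coordinate $x$ with $Q(\infty)\ne0$. Then $z$ induces a nonzero functional on $R=\F_q[x]/(Q)$. Its kernel is spanned by a unit $u$, since otherwise $z$ would be a multiple of the evaluation at a zero of $Q$. The group $G=R^\times/\F_q^\times$ has order $q-1$, $q$ or $q+1$. The map $P\mapsto l_P$ embeds in $G$ the points of $\cA$ that are not zeros of $Q$, and the class of $u$ is not a product of $d$ distinct elements of the image. Lemma~\ref{lem:sums} gives $|\cA|-2\le(q+1)/2$.
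\end{proof}

Suppose that $Y$ is a normal rational curve. If $A\subseteq Y$, we have case (1) of Theorem~\ref{thm:structure}. Otherwise, identify hyperplanes with binary forms of degree $k-1$. Each point of $A\setminus Y$ is then a functional as in Lemma~\ref{lem:chord}, with $\cA=A\cap Y$. So it lies on a chord, and $n\le(q+5)/2+3$. This is case (2).

\subsection{The case $\deg Y=k$}

Here $A\subseteq Y$. Let $g$ be the genus of the normalization of $Y$, and let $c$ be the codimension of the hyperplane sections in their complete linear system. By the theorems of Clifford and Riemann--Roch, $g+c=1$.

Suppose that $g=0$. The hyperplane sections form the kernel of a functional $z$ on the binary forms of degree $k$. This kernel has no base point, so $z$ is not a multiple of an evaluation. By (C3), at least $n-1$ points of $A$ are nonsingular, and Lemma~\ref{lem:chord} applies to them. Hence $n\le(q+7)/2$, and $Y$ is the projection of a normal rational curve of $\PP^k$ from a point on a chord but off the curve. So $Y$ has a node or a cusp. This is case (3).

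Suppose that $g=1$. Then $Y$ is an elliptic normal curve, and $k$ points lie on a hyperplane exactly when their sum is a fixed element of $Y(\F_q)$. Lemma~\ref{lem:sums} gives $n\le|Y(\F_q)|/2$. This is case (4), and Theorem~\ref{thm:structure} is proved.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By duality we may assume that $k\le n/2$. For large $q$ we have $n>q/2\ge q^{1-\delta}$, so Theorem~\ref{thm:structure} applies. In cases (2), (3) and (4) we have $n\le\frac{q+1}2+\sqrt q$, using Hasse's bound in the last case. So case (1) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:segre}]
Again assume that $k\le n/2$. If $k\ge q^{1/3}$, apply Theorem~\ref{thm:main}. Otherwise $n>q-\sqrt q/4+k$ for large $q$. An arc of $\PG(k-1,q)$ of this size lies on a normal rational curve, by Thas \cite{Thas} if $q$ is odd and $k\ge3$, and by Storme and Thas \cite{ST} if $q>2$ is even and $k\ge5$.
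\end{proof}

\section{Conclusions}\label{sec:concl}

Over large fields, an MDS code of length at least $q^{1-\delta}$ whose dimension and redundancy are at least $q^\eps$ comes from a rational or elliptic curve, up to duality and three coordinates. In particular, if $q$ is a large odd square and $q^\eps\le k\le q/2-q^\eps$, then the longest MDS code of dimension $k$ that is not a GRS code has length exactly $\frac{q+1}2+\sqrt q$.

Three questions remain open. First, the constant $q_0$ in our proof is very large and we have not estimated it, so finitely many fields of characteristic three are still undecided in Problem~\ref{prob}~(II). Second, Proposition~\ref{prop:rigid} needs many choices for the set $F$, and hence a large dimension. It would be interesting to know whether Theorem~\ref{thm:main} holds as soon as $k$ and $n-k$ exceed an absolute constant. Third, we do not know the best value of $\delta$ in Theorem~\ref{thm:structure}.

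\end{document}
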